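# Bose particles in a box at fixed density. The ground state vector and the hydrodynamic action

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading asymptotics of the ground state wave function of an interacting Bose gas in the thermodynamic limit. The dimension $d\ge1$, the density and the pair potential are fixed, and no parameter is assumed to be small. In a box of side $L$, at configurations with macroscopic density profile $n$, the wave function equals $\exp[-L^{d+1}(\mathcal S(n)+o(1))]$. Here $\mathcal S$ is the least imaginary-time action of a compressible fluid whose equation of state is the exact ground state energy density. We also prove the corresponding large deviation principle in infinite volume. It gives the exact exponential rate of the probability of a large hole, as predicted by Abanov's instanton formula. Near equilibrium, $\mathcal S$ reduces to the phonon factor of Feynman, Reatto and Chester.

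**Summary of contents**

- Sections 1 and 2 introduce the model, the hydrodynamic action and the notation.
- Section 3 outlines the method, states the results and proves the upper bound on probabilities.
- Section 4 constructs many-body states that follow a prescribed macroscopic flow. This gives the lower bound and completes the proofs.
- Section 5 is an Appendix with three deferred proofs.

## 1. Introduction: the ground state of a Bose gas at fixed density

What does the ground state vector of a Bose gas look like when the box grows while the density and the interaction stay fixed? Pizzo [Pi1] singles this out as an open problem. He constructs a convergent expansion of the vector for a three-modes Bogoliubov Hamiltonian, in arbitrarily large boxes of high density when $d\ge3$.

For the complete Hamiltonian, the vector is understood in the mean field limit [Se], [LNSS], [Pi3], [BPS], where large deviations have also been studied [Ra]. The spectral results of [DN] allow the box to grow, but the density must grow with it. At fixed density, the energy [FS] and, recently, condensation and depletion [OA] have been obtained for dilute gases. These results need a small parameter and do not give the asymptotics of the wave function.

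Physicists expect the large-scale behavior of the wave function to be hydrodynamic at any coupling. Following Landau [La] and Feynman [Fe], Reatto and Chester [RC] argued that the zero-point motion of sound produces a Jastrow factor of infinite range. Abanov [Ab] proposed that a large deviation of the density, such as a hole, is created by an optimal flow in imaginary time. This proposal has been developed for one-dimensional fluids; see [YGK], [HZ].

The rigorous counterparts known to us use special structure. They concern free fermions and random matrices [Wi], [GZ], or dimers and related height functions [CKP], [Sh]. For the XXZ model in any dimension, Crawford, Ng and Starr [CNS] obtained the order $L^{d+1}$ of the emptiness exponent by reflection positivity. Here we prove the hydrodynamic formula, with its exact constant, for continuum bosons with a general bounded pair interaction.

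In units $\hbar=2m=1$, the Hamiltonian of $N$ bosons on the torus $\Lambda=\mathbb R^d/L\mathbb Z^d$ is
$$H_N=-\sum_{i=1}^N\Delta_i+V(X),\qquad V(X)=\sum_{i<j}v_L(x_i-x_j),$$
where $v_L$ is the periodization of $v$. Its ground state energy is $E_N$. Its normalized ground state $\Psi$ is unique, strictly positive, translation invariant and of class $C^1$. For a configuration $X$ put
$$q_X(y)=\#\{i:|x_i-y|\le1\},\qquad Q(X)=\int q_X(y)^2\,dy .$$

**Definition 1.1.** The pair potential $v:\mathbb R^d\to\mathbb R$ is even and measurable, and satisfies:

1. $|v(x)|\le C\langle x\rangle^{-d-\gamma}$ for some $0<\gamma<1$, where $\langle x\rangle=1+|x|$.
2. (Superstability.) There are $a>0$ and $b$ such that $\sum_{i<j}v(x_i-x_j)\ge aQ(X)-bk$ for every configuration of $k$ points in $\mathbb R^d$.

**Remark 1.2.** Given condition 1, condition 2 holds if $v\ge0$ and $v$ is bounded away from zero near the origin. It also holds if $v$ is continuous and of positive type with $\int v>0$. Thus the interaction $\phi/\rho$ of [Pi1], with a smooth momentum cutoff independent of $L$, is covered at every density.

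Our main result is
$$\log\Psi(X)=-L^{d+1}\big(\mathcal S(n)+o(1)\big)$$
for configurations with macroscopic profile $n$. The exponent $d+1$ is that of a space-time volume: to rearrange the gas over distances of order $L$ takes an imaginary time of order $L$.

## 2. The energy density and the hydrodynamic action

Let $E^D(k,\ell)$ be the ground state energy of $k$ particles in a cube of side $\ell\ge1$ with Dirichlet boundary conditions. Superstability and a product trial state give
$$ck^2\ell^{-d}-bk\le E^D(k,\ell)\le Ck^2\ell^{-d}+Ck\ell^{-2}.$$
We use the standard thermodynamic limit (see [Ru, Ch. 3]). If $\ell\to\infty$ and $k/\ell^d\to n\ge0$, then $E^D(k,\ell)/\ell^d\to e(n)$. The function $e$ is continuous and convex, and $cn^2-bn\le e(n)\le Cn^2$. Consequently
$$\ell^{-d}\min_k\,[E^D(k,\ell)-\lambda k]\longrightarrow-p(\lambda),\qquad p(\lambda):=\sup_{n\ge0}\,[\lambda n-e(n)]\ge0, \tag{2.1}$$
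locally uniformly in $\lambda$.

Fix $\rho>0$ and a subgradient $\mu$ of $e$ at $\rho$, and define
$$\hat e(n)=e(n)-e(\rho)-\mu(n-\rho)=e(n)-\mu n+p(\mu)\ge0 .$$
Some statements use a compressibility condition:

**(C)** $\quad\hat e(n)=\frac12e''(\rho)(n-\rho)^2+o((n-\rho)^2)$ as $n\to\rho$, with $0<e''(\rho)<\infty$.

Under (C), convexity and quadratic growth give $\hat e(n)\asymp(n-\rho)^2$ on $[0,\infty)$. The velocity of sound is then $c_s=\sqrt{2\rho e''(\rho)}$.

We observe the gas at a scale $R\to\infty$, in one of two settings.

- **(T)** The scale of the box: $R=L$, $N/L^d\to\rho$ and $\mathbb X=\mathbb R^d/\mathbb Z^d$.
- **(I)** Infinite volume: $L/R\to\infty$ at any rate, $N$ minimizes $E_N-\mu N$, and $\mathbb X=\mathbb R^d$. In this setting (C) is assumed, and positions are represented in $[-L/2,L/2)^d$.

The *profile* of a configuration is the measure $\nu_X=R^{-d}\sum_i\delta_{x_i/R}$ on $\mathbb X$. Measures carry the vague topology.

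A *flow starting at* a measure $n_0$ is a pair of locally integrable functions $n\ge0$ and $j$ on $[0,\infty)\times\mathbb X$ such that
$$\int\varphi(0,\cdot)\,dn_0+\iint(n\,\partial_t\varphi+j\cdot\nabla\varphi)=0\qquad\text{for all }\varphi\in C_c^\infty([0,\infty)\times\mathbb X). \tag{2.2}$$
We define
$$\mathcal A(n,j)=\int_0^\infty\!\!\int_{\mathbb X}\Big(\frac{|j|^2}{4n}+\hat e(n)\Big)dx\,dt,\qquad \mathcal S(n_0)=\inf\{\mathcal A(n,j):(n,j)\text{ starts at }n_0\}.$$
In (T) we set $\mathcal S(n_0)=\infty$ unless $n_0$ has mass $\rho$. The functional $\mathcal S$ is convex. Variational problems of this form also occur in mean field games [LL].

By convex duality (see [Sa]), $\mathcal A(n,j)$ is the supremum of
$$\iint\big[(W-|w|^2)\,dn+w\cdot dj\big]-\iint\big[p(\mu+W)-p(\mu)\big] \tag{2.3}$$
over continuous, compactly supported functions $W$ and vector fields $w$ on $[0,\infty)\times\mathbb X$. If $n\ge0$ and $j$ are merely measures, finiteness of the supremum forces them to be absolutely continuous.

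**Lemma 2.1.** *Let measures $(n^m,j^m)$, with $n^m\ge0$, satisfy (2.2) with data $n_0^m\ge0$. Suppose that for each $(W,w)$ the upper limit of (2.3) is at most $A$. Then a subsequence of $n^m_0$ converges to a measure at which a flow of action at most $A$ starts. In particular, $\mathcal S$ has compact sublevel sets, and its defining infimum is attained when finite.*

*Proof.* The choice $w=0$, $W\ge0$ shows that $n^m$ is locally bounded. The choice $W=0$ and the uniform boundedness principle give the same for $j^m$. Then (2.2) gives it for $n_0^m$. Pass to vague limits in (2.2) and (2.3). ∎

Under (C), it follows that $\mathcal S$ vanishes only at the constant profile $\rho$.

**Notation and elementary facts.**

1. $\mathbb P$ is the probability measure $\Psi^2dX$. For a probability density $P$ of labelled particles, not necessarily symmetric, put
$$I(P)=\int|\nabla\sqrt P|^2,\qquad \mathsf E(P)=I(P)+\int VP .$$
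For $N$ particles, the excess energy is
$$\mathcal E(P)=\mathsf E(P)-E_N=\int\Psi^2\,|\nabla(\sqrt P/\Psi)|^2\ge0 .$$
We write $\mathsf H(P)$ for the entropy of the *symmetrization* of $P$ relative to $\mathbb P$. If $P$ is supported in a symmetric event $F$, Jensen's inequality gives $\mathbb P(F)\ge e^{-\mathsf H(P)}$.

2. The part $I_J$ of $I$ containing the derivatives in a set $J$ of labels is convex and homogeneous of degree one. Hence it does not increase if independent noise is added. Nor does it increase if the other particles are discarded, or moved by a random rule that does not involve the particles in $J$.

3. Let $\sum_\alpha\chi_\alpha^2=1$. Give each particle the color $\alpha$ with probability $\chi_\alpha(x_i)^2$, independently. The conditional laws given the colors have average kinetic energy
$$I(P)+\mathbb E\sum_{i,\alpha}|\nabla\chi_\alpha(x_i)|^2.$$
This is the IMS formula.

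4. The interaction between two configurations $X,X'$ is bounded in absolute value by
$$C\iint\langle x-y\rangle^{-d-\gamma}q_X(x)q_{X'}(y)\,dx\,dy.$$
In particular $|V|\le CQ$. Periodic repetition shows that superstability holds on the torus, with a different $b$. For fixed $r>0$, $Q(X)$ is comparable to the number of pairs $(i,j)$, including $i=j$, with $|x_i-x_j|\le r$.

5. $G$ is a Gaussian vector with independent coordinates of variance $2$. We have $\mathbb E\,Q(X+sG)\le CQ(X)$ for $0\le s\le1$.

6. In both settings, superstability gives $N+|E_N|+I(\Psi^2)+\int Q\,d\mathbb P\le CL^d$. By translation invariance, $\int q_X(y)^2d\mathbb P$ and the kinetic energy density are bounded.

7. $\mathsf d$ denotes the quadratic Wasserstein distance between finite measures, each normalized to mass one. The symbol $o(\cdot)$ refers to $R\to\infty$ with all other parameters fixed.

## 3. Entropy and action

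### 3.1 Outline of the method

The relative entropy of a state with respect to $\mathbb P$ is twice the least action needed to reach it from the ground state. This action is the time integral of the excess energy plus the kinetic energy of the transport.

In one direction, we let a state relax to $\mathbb P$ and record only its one-particle density and current. Local energy bounds show that the resulting macroscopic flow has no larger action.

In the other direction, we are given a macroscopic flow. We fill small cubes with exact Dirichlet ground states and move the cubes rigidly. After a short time we redistribute the particles among new cubes. A redistribution over a distance $\delta R$ costs only $O(\delta R^{d+1})$, whatever the microscopic structure of the states. For this reason we need no information about the phase of the gas.

Several ingredients are known. The entropy–action relation is a form of the energy–dissipation principle [AGS], and is related to stochastic mechanics [GM]. Cutting into cubes is the classical method of [Ru]. The redistribution uses McCann's monotone interpolation [Mc]. For the passage from entropy bounds to large deviations, compare [Ma].

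### 3.2 Statement of the results and role of the assumptions

**Theorem 3.1 (The ground state vector).** *In setting (T), for any $\rho>0$, let $X_L$ be configurations with $\sup_LL^{-d}Q(X_L)<\infty$ and $\nu_{X_L}\to n$. Then $\mathcal S(n)<\infty$ and*
$$\lim_{L\to\infty}L^{-d-1}\log\Psi(X_L)=-\mathcal S(n).$$

**Theorem 3.2 (Large deviations).** *In both settings, for every closed set $F$ and every open set $U$ of measures,*
$$\limsup R^{-d-1}\log\mathbb P(\nu_X\in F)\le-2\inf_F\mathcal S,$$
$$\liminf R^{-d-1}\log\mathbb P(\nu_X\in U)\ge-2\inf_U\mathcal S .$$

**Theorem 3.3 (Holes).** *In setting (I), let $\Omega\subset\mathbb R^d$ be nonempty, bounded, open and convex. Then $h(\Omega):=\inf\{\mathcal S(n):n(\Omega)=0\}$ is positive and finite, and*
$$\lim R^{-d-1}\log\mathbb P(\text{there is no particle in }R\Omega)=-2h(\Omega).$$

**Proposition 3.4 (Phonons).** *Assume (C). For $f\in C_c^\infty(\mathbb X)$ with $\int f=0$,*
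$$\lim_{\delta\to0}\delta^{-2}\mathcal S(\rho+\delta f)=\frac{c_s}{4\rho}\,\langle f,(-\Delta)^{-1/2}f\rangle .$$

We comment on these statements.

1. For small macroscopic modulations, Theorem 3.1 and Proposition 3.4 give the Jastrow form $\exp[-\frac12\iint u(x-y)\,\delta n(x)\,\delta n(y)]$ with $\hat u(k)=c_s/(2\rho|k|)$. In three dimensions this is the tail $u(x)=c_s/(4\pi^2\rho|x|^2)$ of [RC]. The associated Gaussian law has Feynman's structure factor $|k|/c_s$.

2. At configurations with $Q\le CL^d$, a Jastrow exponent decaying as in Definition 1.1 is $O(L^d)$. Under (C), Theorem 3.1 shows that $\log\Psi$ is of order $L^{d+1}$ at every nonconstant profile. So no expansion of $\log\Psi$ with terms that are summable uniformly in the volume can hold in the thermodynamic limit.

3. In (T) nothing is assumed beyond Definition 1.1, and phase coexistence is allowed. In (I), condition (C) serves to localize flows in space. For smooth potentials it holds for almost every chemical potential with positive density; see Remark 5.1.

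4. The results concern macroscopic deviations. They do not give the law of typical fluctuations or a lower bound on the excitation spectrum. Hard cores and point interactions are not covered.

### 3.3 Control of the energy and of the entropy

The first lemma is proved in the Appendix.

**Lemma 3.5.** *For $W\in C_c(\mathbb X)$, uniformly in the $N$-particle density $P$,*
$$R^{-d}\mathcal E(P)\ge\mathbb E_P\int W\,d\nu_X-\int_{\mathbb X}[p(\mu+W)-p(\mu)]-o(1).$$
*In setting (T), moreover, $E_N/L^d\to e(\rho)$.*

Let $Z_t\in\Lambda^N$, $0\le t\le T$, be a random, piecewise $C^1$ path whose laws have densities $P_t$. Its *cost* is
$$\int_0^T\Big(\mathcal E(P_t)+\tfrac14\mathbb E|\dot Z_t|^2\Big)dt .$$

**Lemma 3.6.** *If $\mathsf H(P_0)<\infty$, then $\frac12\mathsf H(P_T)\le\frac12\mathsf H(P_0)+\text{cost}$.*

*Proof.* A uniformly random relabelling does not increase the cost, so we may take $P_t$ symmetric. Replace $Z_t$ by $Z_t+\epsilon G$. The density $P$ and the current $J$ are then smooth in space, and $P>0$. They satisfy $\partial_tP+\operatorname{div}J=0$ and $\int|J|^2/P\le\mathbb E|\dot Z|^2$. Therefore
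$$\frac12\frac d{dt}\mathsf H(P)=\int J\cdot\nabla\log\frac{\sqrt P}{\Psi}\le\frac14\int\frac{|J|^2}P+\mathcal E(P).$$
Integrate and let $\epsilon\to0$. The noise increases neither $I$ nor $\int P\log P$. The terms containing $V$ and $\log\Psi$ converge, because these functions are bounded at fixed $N,L$. At time $T$, use lower semicontinuity of the entropy. ∎

### 3.4 The upper bound in Theorem 3.2

**Lemma 3.7.** *Let $F_R$ be symmetric events with $\mathbb P(F_R)\ge\exp(-2AR^{d+1})$ along a sequence. Then the conditional mean profiles $\mathbb E[\nu_X\mid F_R]$ are precompact, and each limit point has $\mathcal S\le A$.*

*Proof.* Let $P_0$ be the conditional density. Define $P_t=f_t\Psi^2$ by
$$\partial_tf=\Psi^{-2}\operatorname{div}(\Psi^2\nabla f).$$
The current is $J=-\Psi^2\nabla f$, and for $t>0$
$$-\frac d{dt}\mathsf H(P_t)=\int\frac{|J_t|^2}{P_t}=4\mathcal E(P_t).$$
Since $\mathsf H(P_0)=-\log\mathbb P(F_R)$, we obtain
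$$\int_0^\infty\Big(\mathcal E(P_t)+\frac14\int\frac{|J_t|^2}{P_t}\Big)dt\le AR^{d+1}. \tag{3.1}$$

Define the macroscopic density and current by
$$n^R_t=\int\nu_X\,P_{Rt}\,dX,\qquad j^R_t=R^{-d}\int\sum_i\delta_{x_i/R}\,(J_{Rt})_i\,dX .$$
They satisfy (2.2). Completing the square gives
$$\int w\cdot dj_t^R-\int|w|^2dn_t^R\le\frac{R^{-d}}4\int\frac{|J_{Rt}|^2}{P_{Rt}} .$$
Apply Lemma 3.5 to $W(t,\cdot)$ and integrate in $t$. Its errors are uniformly bounded, by comparison with a single function dominating all the $W(t,\cdot)$. By dominated convergence and (3.1), the upper limit of (2.3) is at most $A$. Lemma 2.1 concludes the proof. ∎

Now let $F$ be closed, and suppose that $\mathbb P(\nu_X\in F)\ge\exp(-2AR^{d+1})$ along a sequence. The conditional laws of $\nu_X$ have locally bounded means, so they are tight. Choose a point $n\in F$ in the support of a limit law, and a decreasing base of closed convex neighborhoods $U_m$ of $n$.

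We can choose $R_m\to\infty$ so that $U_m$ has conditional probability at least $1/R_m$. Apply Lemma 3.7 to the events $\{\nu_X\in F\cap U_m\}$, with any constant larger than $A$. Their conditional means lie in $U_m$ and so converge to $n$. Hence $\mathcal S(n)\le A$, which proves the upper bound. ∎

In particular, $\nu_X\to\rho$ in probability under (C).

## 4. Construction of states with a prescribed profile

Let $B=\mathbb X$ in (T), and let $B$ be a cube centered at the origin in (I). We divide the particles into $k$ *mobile* ones, with configuration $X$ in $RB$, and $N-k$ *frozen* ones, with configuration $X'$. In (T) all particles are mobile. Write
$$\mathsf E=\mathsf E_{\rm mob}+\mathsf E_{\rm fr}+\mathbb E\,V(X,X'),$$
where $V(X,X')$ is the interaction between the two groups. Each of the first two terms consists of the kinetic energy and the internal interaction of its group.

Our paths move only the mobile particles, by rules that do not involve $X'$. Hence $\mathsf E_{\rm fr}$ never exceeds its initial value.

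Put $Q_R(X')=\int\langle y/R\rangle^{-d-\gamma}q_{X'}(y)^2dy$. If the two groups are at distance at least $g$, where $0\le g\le R$, then fact 4 and the Cauchy–Schwarz inequality give
$$|V(X,X')|\le C_B\langle g\rangle^{-\gamma}\big(Q(X)+Q_R(X')\big). \tag{4.1}$$
With $g=0$, this remains true in expectation when $sG$ is added to $X$, $0\le s\le1$. Indeed, a Gaussian average preserves the decay of $|v|$.

### 4.1 Redistribution of the particles

**Lemma 4.1.** *Let $(X,X')$ have density $P$. Let $Y$ be an independent, possibly deterministic, configuration of $k$ points in $RB$. Suppose that*
$$\mathcal E(P)+I_{\rm mob}(P)+\mathbb E\big[Q(X)+Q(Y)+Q_R(X')\big]\le KR^d,\qquad \mathbb E\,\mathsf d(\nu_X,\nu_Y)^2\le\delta^2 .$$
*Then, up to relabelling, one can pass from $P$ to the law of $(Y+G,X')$ at a cost of at most $C(\delta R^{d+1}+R^d)$. If the law of $Y$ has $I\le KR^d$, one can pass to the law of $(Y,X')$ with the same bound. The constant $C$ depends only on $K$, $B$ and $v$.*

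*Proof.* Note that $k\le CR^d$. Label $Y$ so as to minimize $\sum_i|x_i-y_i|^2$. The minimum equals $kR^2\mathsf d(\nu_X,\nu_Y)^2$. Put $Z_s=(1-s)X+sY$, using shortest segments on the torus.

Optimality under the exchange of two targets gives $(x_i-x_j)\cdot(y_i-y_j)\ge0$. On the torus this holds for every lift of the two segments. Therefore
$$|(Z_s)_i-(Z_s)_j|\ge\max\{(1-s)|x_i-x_j|,\ s|y_i-y_j|\}.$$
By fact 4, $Q(Z_s)\le C(Q(X)+Q(Y))$.

We use three successive paths:

- $X+tG$ for $0\le t\le1$;
- $Z_{t/(\delta R)}+G$ for $0\le t\le\delta R$;
- if required, $Y+(1-t)G$ for $0\le t\le1$, with the original labelling of $Y$ restored.

On the first and third paths, $I_{\rm mob}\le KR^d$ by fact 2. On the second, the mobile variables are a mixture of Gaussians, so $I_{\rm mob}\le Ck$. On all three, the potential terms involving mobile particles are $O(R^d)$ in expectation, by facts 4 and 5 and (4.1). Thus $\mathcal E\le CR^d$ throughout.

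The velocity terms contribute $O(R^d)$ on the first and third paths. On the second they contribute at most $kR^2\delta^2/(4\delta R)$. ∎

### 4.2 The initial state

It suffices to prove lower bounds along some subsequence of an arbitrary sequence.

**Lemma 4.2.** *Along a subsequence there is a profile $\bar n$ with $\mathcal S(\bar n)=0$, equal to $\rho$ in (I) and belonging to $L^2$ in (T), with the following property. For each $\delta>0$ there are densities $P_0$, with $k/R^d\to\rho|B|$, such that for large $R$*
$$\mathsf H(P_0)=o(R^{d+1}),\qquad \mathbb E\,\mathsf d(\nu_X,\bar n1_B)^2\le\delta^2,$$
$$\mathcal E(P_0)+I_{\rm mob}(P_0)+\mathbb E[Q(X)+Q_R(X')]\le KR^d,$$
$$\mathsf E_{\rm fr}(P_0)\le E_N-R^d|B|e(\rho)+o(R^d). \tag{4.2}$$
*Here $K$ is independent of $\delta$. In (I), the frozen particles are outside $RB$ or within unit distance of its boundary.*

*Proof in (T).* If $\nu_X\to n$ and $Q(X)\le ML^d$, then $\|n\|_2^2\le CM$. By fact 6, a limit law of $\nu_X$ under $\mathbb P$ therefore has a point $\bar n\in L^2$ in its support. Every neighborhood of $\bar n$ has probability bounded below. The upper bound in Theorem 3.2 and lower semicontinuity give $\mathcal S(\bar n)=0$.

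Take $P_0$ proportional to $\chi^2\Psi^2$, where $\chi=(1-\mathsf d(\nu_X,\bar n)/\delta)_+$. The normalization is bounded below, and $|\nabla\chi|^2\le(\delta^2NL^2)^{-1}$. Hence $\mathsf H(P_0)=O(1)$ and $\mathcal E(P_0)\to0$. Superstability bounds $I$ and $Q$. Finally, (4.2) follows from $E_N/L^d\to e(\rho)$.

*Proof in (I).* Color the particles of the ground state mobile or frozen, with a transition layer of unit width just inside the boundary of $RB$. Let $w_k$ be the probability of having $k$ mobile particles, and let $P_k$ be the conditional density. Then $\mathsf H(P_k)\le-\log w_k$.

By facts 3, 4 and 6 and the convergence $\nu_X\to\rho$, the $w_k$-averages of the following nonnegative quantities have the indicated sizes:

- $\mathcal E(P_k)$ is $O(R^{d-1})$;
- $\mathbb E|V(X,X')|$ is $O(R^{d-\gamma})$;
- $I_{\rm mob}+\mathbb E[Q(X)+Q_R(X')]$ is $O(R^d)$;
- $\mathbb E\,\mathsf d(\nu_X,\rho1_B)^2$ is $o(1)$.

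The values of $k$ with $k/R^d=\rho|B|+o(1)$ and $w_k\ge R^{-d-1}$ have total weight tending to one. By Markov's inequality, for one of them each quantity above is at most ten times its average. Use this $P_k$.

The mobile particles satisfy Dirichlet conditions in $RB$, so $\mathsf E_{\rm mob}\ge R^d|B|e(\rho)-o(R^d)$. Subtracting this from $\mathsf E(P_k)$ gives (4.2). ∎

### 4.3 Following a macroscopic flow

Call a flow on $[0,T]$ *regular* if it is a finite concatenation of smooth flows with $n>0$. We require mass $\rho$ in (T). In (I) we require $(n,j)=(\rho,0)$ outside a compact set, and $n=\rho$ at one of the two end times. Then $\int(n(t)-\rho)=0$ for all $t$. Time reversal preserves regularity and the action.

In (I), choose $B$ to contain this compact set in its interior. Put $u=j/n$, and let $\Gamma$ be a large multiple of $1+\operatorname{Lip}(u)$. For small $\tau>0$, partition $B$ into equal cubes $D$ of side $\epsilon\in[\tau^2/2,\tau^2]$.

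For a time $t$, choose integers $k_D$ with sum $k$ and $k_D/R^d\to\int_Dn(t)$. In each $RD$, take the concentric cube of side $(1-\Gamma\tau)\epsilon R$ and put in it the Dirichlet ground state of $k_D$ particles. Take these states independent of each other and of $X'$. We call the resulting density the *block state* $P[t]$.

Superstability bounds the kinetic energy and the expectation of $Q$ in each cube by $C(k_D+k_D^2/|RD|)$. The cubes are separated from each other and from $X'$ by at least $c\tau^3R$, so all these mutual interactions are $o(R^d)$. Since $e$ is locally Lipschitz on $(0,\infty)$, (4.2) gives
$$\mathcal E(P[t])\le R^d\Big(\int_B\hat e(n(t))+C'\tau+o(1)\Big). \tag{4.3}$$
Here and below, $C'$ may depend on the flow and on $B$, but not on $\tau$.

**Proposition 4.3.** *For a regular flow and the subsequence of Lemma 4.2,*
$$\tfrac12\mathsf H(P[T])\le R^{d+1}\Big(\mathcal A(n,j)+C\,\mathsf d\big(n(0)1_B,\bar n1_B\big)+C'\tau+o(1)\Big).$$
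*The constant $C$ depends on the flow only through an upper bound for $\|n(0)\|_{L^2(B)}$.*

*Proof.* Start from Lemma 4.2 with $\delta=\tau$, and pass to $P[0]$ by Lemma 4.1. This accounts for the term containing $\mathsf d$.

Choose a time grid $t_m$ with steps in $[\tau/2,\tau]$ that contains the break points of the flow. Starting from $P[t_m]$, translate each occupied cube rigidly with velocity $u(t_m+,x_D)$ for the time $(t_{m+1}-t_m)R$. Here $x_D$ is the center of $D$.

By the choice of $\Gamma$, the cubes remain separated by $c\tau^3R$. In (I), those near the boundary of $RB$ do not move. Thus (4.3) holds during the motion. The cost of this step is at most
$$(t_{m+1}-t_m)R^{d+1}\Big(\int_B\Big[\frac{|j|^2}{4n}+\hat e(n)\Big](t_m+)+C'\tau+o(1)\Big).$$

The exact flow map of $u$ transports $n(t_m)$ to $n(t_{m+1})$. On each $D$ it differs from our translation by $O(\tau^2)$. Hence every profile in the support of the translated state is within $\mathsf d$-distance $C'\tau^2+o(1)$ of $n(t_{m+1})1_B$. The same holds for $P[t_{m+1}]$. Lemma 4.1 passes from one state to the other at a cost of at most $(C'\tau^2+o(1))R^{d+1}$.

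There are $O(1/\tau)$ steps. Sum the costs and apply Lemma 3.6. ∎

The last ingredient is proved in the Appendix.

**Lemma 4.4.** *Let $\mathcal S(n_0)<\infty$, and let $\eta$ be a smooth, compactly supported probability density. Then $n_0*\eta-\rho\in L^2\cap L^\infty$. For each $\delta>0$ there is a regular flow from a profile $\tilde n_0$ to $\rho$ such that*
$$\mathcal A\le\mathcal S(n_0)+\delta,\qquad\|\tilde n_0-n_0*\eta\|_{L^2\cap L^\infty}\le\delta .$$

Reverse this flow, so that it runs from $\rho$ to $\tilde n_0$. In (T), precede it by a flow from Lemma 4.4 applied to $\bar n$. That flow has arbitrarily small action. Its initial profile is arbitrarily close to $\bar n$ in $\mathsf d$, with $L^2$ norm at most $\|\bar n\|_2+1$.

Proposition 4.3 then provides, for all small $\tau$ and large $R$, a block state $\tilde P$ with profile $\tilde n_0$ and
$$\tfrac12\mathsf H(\tilde P)\le R^{d+1}\big(\mathcal S(n_0)+2\delta\big). \tag{4.4}$$

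### 4.4 Proofs of the theorems

*Proof of the lower bound in Theorem 3.2.* Let $n_0\in U$ with $\mathcal S(n_0)<\infty$. We may assume that $U$ is defined by finitely many compactly supported test functions. In (I), choose $B$ to contain their supports in its interior.

Take $\eta$ sufficiently concentrated and $\delta$ sufficiently small that $\tilde n_0\in U$. For small $\tau$ and large $R$, the state $\tilde P$ is supported in the event that the profile belongs to $U$. By (4.4) and fact 1, this event has probability at least $\exp[-2R^{d+1}(\mathcal S(n_0)+2\delta)]$. ∎

*Proof of Theorem 3.1.* The bound on $Q(X_L)$ implies $n\in L^2$. Put $\xi=\nabla\Delta^{-1}(n-\rho)$. The flow
$$n(t)=(1-t^2)n+t^2\rho,\qquad j(t)=2t\xi,\qquad0\le t\le1, \tag{4.5}$$
continued by $(\rho,0)$, has finite action because $n(t)\ge t^2\rho$. So $\mathcal S(n)<\infty$.

Let $\omega_t$ be Brownian motion with generator $\Delta$, so that $\omega_1$ has the law of $G$. The Feynman–Kac formula reads
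$$\Psi(X)=\mathbb E\Big[e^{-\int_0^1(V(X+\omega_t)-E_N)dt}\,\Psi(X+\omega_1)\Big]. \tag{4.6}$$

*Lower bound.* Apply (4.4) with $n_0=n$. Then use Lemma 4.1 with $Y=X_L$ to pass to the law $P$ of $X_L+G$. Since $\|\tilde n_0\|_2\le\|n\|_2+1$, the constant in that lemma is independent of $\eta$ and $\delta$ once $\tau$ is small. The distance $\mathsf d(\tilde n_0,n)$ can be made arbitrarily small. Hence, for any $\delta'>0$ and large $L$,
$$\tfrac12\mathsf H(P)\le L^{d+1}(\mathcal S(n)+\delta').$$
Every probability density $P'$ on $\Lambda^N$ satisfies $\int P'\log P'\ge-dN\log L$. Therefore
$$\mathbb E\log\Psi(X_L+G)\ge-\tfrac12\mathsf H(P)-CL^d\log L .$$
Jensen's inequality in (4.6), with facts 4–6, gives
$$\log\Psi(X_L)\ge\mathbb E\log\Psi(X_L+G)-CL^d.$$
This proves the lower bound.

*Upper bound.* Stability and (4.6) give $\Psi(X)\le e^{CL^d}\mathbb E\,\Psi(X+G)$. For any event $F$, the Cauchy–Schwarz inequality gives
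$$\mathbb E[(1_F\Psi)(X+G)]\le C^N\mathbb P(F)^{1/2}.$$
In particular, $\|\Psi\|_\infty\le e^{CL^d}$.

Let $F$ be the event that the profile lies in a fixed closed neighborhood of $n$. For large $L$, we have $X_L+G\in F$ whenever $|G|^2\le L^{d+3/2}$. The opposite inequality has probability at most $\exp(-cL^{d+3/2})$. Thus
$$\Psi(X_L)\le e^{CL^d}\big(\mathbb P(F)^{1/2}+e^{-cL^{d+3/2}}\big).$$
Apply Theorem 3.2, shrink the neighborhood, and use the lower semicontinuity of $\mathcal S$. ∎

*Proof of Theorem 3.3.* The set $\{n:n(\Omega)=0\}$ is closed and does not contain $\rho$. Theorem 3.2 gives the upper bound, and Lemma 2.1 gives $h(\Omega)>0$.

Choose a smooth, compactly supported field $\xi$ with $\operatorname{div}\xi\ge-\rho$ everywhere and equality on $\Omega$. The flow (4.5) with $n=\rho+\operatorname{div}\xi$ shows that $h(\Omega)<\infty$.

For the lower bound, assume $0\in\Omega$. Dilate a minimizing flow in space and time by a factor $\lambda>1$. Its initial profile $n_0$ vanishes on $\lambda\Omega$, and $\mathcal S(n_0)\le\lambda^{d+1}h(\Omega)$. Fix $\eta$ so concentrated that $n_0*\eta$ vanishes near $\overline\Omega$. In Lemma 4.4 we then have $\tilde n_0\le\delta$ near $\overline\Omega$, and $\|\tilde n_0-\rho\|_{L^2\cap L^\infty}$ is bounded uniformly in $\delta\le1$.

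Fix a vector $z$ with $|z|=\operatorname{diam}\Omega+1$. Choose $B$ to contain $\overline\Omega+[0,1]z$ in its interior. In the block state $\tilde P$, the cubes $D$ that meet $\Omega$ contain at most $C\delta R^d$ particles. Translate these particles by $Rz$, at constant speed, during the time $\sqrt\delta R$. For small $\tau$, the final state has no particle in $R\Omega$.

The translation does not change $I$. It changes the potential energy only through the interaction of the translated particles with the others. This is $O(R^d)$ for the other mobile particles, by fact 4 and the bound on $Q$ in each cube. It is $o(R^d)$ for the frozen ones. Together with (4.3), this gives $\mathcal E\le CR^d$ during the motion, for small $\tau$ and large $R$, with $C$ independent of $\delta$ and $B$.

The velocity term also contributes at most $C\sqrt\delta R^{d+1}$. By (4.4), Lemma 3.6 and fact 1, the hole has probability at least
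$$\exp\big[-2R^{d+1}\big(\lambda^{d+1}h(\Omega)+C\sqrt\delta\big)\big].$$
Let $\delta\to0$, and then $\lambda\to1$. ∎

## 5. Appendix

### Proof of Lemma 3.5

Write $\mathsf K$ for the energy $\mathsf E$ minus $\mu$ times the particle number, and put $W_R(X)=\sum_iW(x_i/R)$.

*Step 1: particles in a cube.* Let $B=\mathbb X$ in (T), or let $B$ be a cube whose side lies in a fixed compact subset of $(0,\infty)$. We claim that, uniformly over all particle numbers $k$ and all densities supported in $RB$,
$$\mathsf K(P)-\mathbb E\,W_R\ge-R^d\Big(\int_Bp(\mu+W)+o(1)\Big). \tag{5.1}$$
Since $p\ge0$, we may assume that the left side is nonpositive. Superstability then gives $k+\mathbb E\,Q\le CR^d$.

Color the particles according to a uniformly shifted grid of side $\ell=R/m$, with transition layers of unit width. Here $m\ge3$ is a fixed integer. The average IMS error is $O(k/\ell)$. Two particles at distance $r$ receive different colors with probability at most $C\langle r\rangle/\ell$. Hence the interaction between different colors is at most $C\ell^{-\gamma}\mathbb E\,Q$. Within the colors, replacing $v_L$ by $v$ costs at most $CL^{-d-\gamma}k^2$. All these errors are $o(R^d)$.

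Each color lies in a cube of side $\ell+2$. Pass to its marginal by fact 2, replace $W$ by its maximum on that cube, and apply (2.1). The resulting Riemann sums give (5.1) as $m\to\infty$.

*Step 2: setting (T).* A Dirichlet trial state in a cube of side $L-\sqrt L$ gives $E_N\le L^d(e(\rho)+o(1))$. Equivalently,
$$E_N-\mu N\le-L^d(p(\mu)-o(1)).$$
Combining this with (5.1) proves both assertions of the lemma.

*Step 3: setting (I).* Let $P$ minimize $\mathcal E(P)-\mathbb E\,W_R$. Using $\Psi^2$ as a trial state shows that the minimum is at most $CR^d$. Put $B_r=[-r,r]^d$, interpreted as the whole torus for $r\ge L/2$. Fix $M$ with $\operatorname{supp}W\subset B_{M/2}$, and define the finite quantity
$$q_*=\sup_{r\ge MR}r^{-d}\,\mathbb E_P\int_{B_r}q_X^2 .$$

For $MR\le r\le L/8$, choose $s$ uniformly in $[r,2r]$. Color the particles "in" and "out", with transition layer $B_{s+1}\setminus B_s$. Below, all quantities are averaged over $s$ and the colors.

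The IMS error is at most $Cr^{d-1}(1+q_*)$. By fact 4, the interaction between the colors is at most
$$Cr^{-\gamma}\,\mathbb E\int\langle y/r\rangle^{-d-\gamma}q_X(y)^2dy\le Cr^{d-\gamma}q_* .$$
With $\varrho=Cr^{d-\gamma/2}(1+q_*)$, we obtain
$$\mathsf K(P)\ge\mathsf K(\text{in})+\mathsf K(\text{out})-\varrho .$$

Next, discard the "in" particles. Insert an independent Dirichlet minimizer of $\mathsf K$ in $B_{s-\sqrt r}$. It has $\mathbb E\,Q\le Cr^d$ and lies at distance at least $\sqrt r$ from the "out" particles. Its interaction with them is therefore at most $\varrho$. Since $N$ minimizes $E_N-\mu N$, (2.1) gives
$$E_N-\mu N\le\mathsf K(\text{out})-\mathbb E|B_s|\,(p(\mu)-o(1))+\varrho .$$
Subtracting the two inequalities yields
$$\mathcal E(P)-\mathbb E\,W_R\ge\big[\mathsf K(\text{in})-\mathbb E\,W_R\big]+\mathbb E|B_s|\,(p(\mu)-o(1))-2\varrho . \tag{5.2}$$

By superstability, the bracket is at least $\frac a2\mathbb E\int_{B_{r-1}}q_X^2-Cr^d$. For $r$ comparable to $L$, we use instead the global bound $\mathbb E\,Q\le CL^d$. It follows that $q_*\le C+CR^{-\gamma/2}q_*$, so $q_*$ is bounded.

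Finally take $r=MR$ in (5.2) and apply (5.1) to the bracket. ∎

### Proof of Lemma 4.4

Take a minimizing flow starting at $n_0$. We have $n-\rho\in L^2$ on bounded time intervals, and globally in (I). Writing $j=\sqrt n\,(j/\sqrt n)$ shows that $j\in L^2+L^{4/3}$ in the same sense.

Convolve in space with $\eta$. By convexity, the action does not increase. The continuity equation shows that $t\mapsto n(t)-\rho$ is now continuous in every Sobolev space $H^s(\mathbb X)$. Its initial value is $n_0*\eta-\rho$.

Replace the flow by $(1-\epsilon)(n,j)+\epsilon(\rho,0)$. Extend it to negative times by making $n$ even and $j$ odd. Then convolve in time with a narrow even kernel. These operations do not increase the action on $t\ge0$, and they change the initial profile arbitrarily little in $L^2\cap L^\infty$. The new flow is smooth and satisfies $\epsilon\rho\le n\le C$.

In (T), choose $T$ for which $\int\hat e(n(T))$ is small. Interpolate linearly from $n(T)$ to $\rho$ during a time $T'$, with current $\nabla\Delta^{-1}(n(T)-\rho)/T'$. The additional action is at most
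$$T'\int\hat e(n(T))+C_\epsilon/T'.$$
It is arbitrarily small if we first choose $T'$ and then $T$.

In (I), the space-time field $(n-\rho,j)$ is divergence free and, by Young's inequality, belongs to every $H^s(\mathbb R^{d+1})$. Such a field is an $H^s$ limit of smooth, compactly supported, divergence-free fields. To see this, remove its lowest frequencies, write the result as the divergence of an antisymmetric tensor, and cut off that tensor.

For large $s$, the convergence is uniform and the traces at $t=0$ converge in $L^2$. The approximating densities are thus bounded away from zero. The actions converge, because the integrand is bounded by a constant times $(n-\rho)^2+|j|^2$. Restricting an approximant to $t\ge0$ gives the required regular flow. ∎

### Proof of Proposition 3.4

Put $\Omega_0=\sqrt{-\Delta}$ and $m(t)=e^{-c_st\Omega_0}f$. For small $\delta$, the pair
$$n=\rho+\delta m,\qquad j=-\delta c_s\nabla\Omega_0^{-1}m$$
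is a flow. Since $e''(\rho)=c_s^2/2\rho$, its action divided by $\delta^2$ tends to
$$\frac{c_s^2}{2\rho}\iint m^2=\frac{c_s}{4\rho}\langle f,\Omega_0^{-1}f\rangle .$$

For the lower bound, let
$$\hat e^*(y)=p(\mu+y)-p(\mu)-\rho y=\frac{y^2}{2e''(\rho)}+o(y^2).$$
For any test function $\varphi$, (2.2) and Young's inequality give
$$\mathcal S(n_0)\ge\int\varphi(0,\cdot)(n_0-\rho)-\iint\Big[\rho|\nabla\varphi|^2+\hat e^*\big(|\nabla\varphi|^2-\partial_t\varphi\big)\Big].$$
Replace $\varphi$ by $\delta\varphi$. Then
$$\liminf_{\delta\to0}\delta^{-2}\mathcal S(\rho+\delta f)\ge\int\varphi(0,\cdot)f-\iint\Big[\rho|\nabla\varphi|^2+\frac{(\partial_t\varphi)^2}{2e''(\rho)}\Big].$$
Take cutoffs of $\varphi=\frac{c_s}{2\rho}\Omega_0^{-1}m$. As $f$ has mean zero, this function decays exponentially in (T) and like $|(t,x)|^{-d}$ in (I). The cutoffs therefore converge in the Dirichlet norm, and the right side tends to $\frac{c_s}{4\rho}\langle f,\Omega_0^{-1}f\rangle$. ∎

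**Remark 5.1.** Suppose that $v\in C^2$ and $|x|^j|\nabla^jv(x)|\le C\langle x\rangle^{-d-\gamma}$ for $j=1,2$. Dilate a Dirichlet ground state by a factor $s$ near one. The first two $s$-derivatives of its energy per particle are bounded, locally uniformly in the density. In the thermodynamic limit, the convex function $e$ is therefore touched from above at each $n>0$ by a parabola of locally bounded curvature. Hence $e'$ is locally Lipschitz on $(0,\infty)$.

For almost every $\mu>e'(0+)$, the derivative $p''(\mu)$ exists and is finite. It is positive by the Lipschitz bound. Thus (C) holds at $\rho=p'(\mu)$, with $e''(\rho)=1/p''(\mu)$.
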